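\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{Rq}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spc}{\operatorname{sp}}
\newcommand{\Xf}{X_{\rm free}}
\newcommand{\HS}{{\rm HS}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[]{Sums of random matrices below the logarithmic threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Concentration inequalities for sums of independent $n\times n$ matrices bounded
by $R$ contain a term $R\log n$. We prove that, whenever the covariance of the
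entries has polynomially small norm, this term can be replaced by
$R\sqrt{\log n}$, up to a power of $\log\log n$, and that the square root is
optimal. No structure is imposed on the covariance or on the rank of the
summands, and the estimate confines the whole spectrum to a neighbourhood of
that of the free model. As a consequence, the number of copies needed to
estimate the mean of a bounded positive semi-definite matrix with weakly
correlated entries is, in the worst case, exactly of order $\sqrt{\log n}$.
\end{abstract}

\maketitle

\section{Introduction}

The classical deviation inequalities for sums of independent random variables
remain true for matrices, at the price of a logarithm of the dimension
(\cite{Rud}, \cite{AW}, \cite{Tro12}). Deciding when this price must be paid
is a basic question of non-asymptotic random matrix theory.

The question has been much studied for sample covariance matrices. If $\xi$ is
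an isotropic random vector of norm $\sqrt n$ in $\mathbb R^n$, then $Cn\log n$
copies of $\xi\xi^t$ suffice to approximate the identity \cite{Rud}. The
logarithm was removed for log-concave vectors in \cite{ALPT}, under a tail
condition on all projections by Srivastava and Vershynin \cite{SV}, and under
$2+\varepsilon$ moments of the marginals by Tikhomirov \cite{Tik}. Youssef
\cite{You} asked the same question in arbitrary rank: given a positive
semi-definite random matrix $B$ with $\E B=I_n$, how many independent copies are
needed to make $\Vert\frac1N\sum_jB_j-I_n\Vert$ small? He proved that $Cn$
copies are enough under a matrix form of the condition of \cite{SV}.

In high rank one expects far fewer. If $\Vert B\Vert$ is bounded by a constant,
the matrix Chernoff inequality gives $N=C\log n$. This cannot be improved in
general: when $B$ is diagonal with independent entries uniform on $\{0,2\}$, the
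sum of $\frac12\log_2n$ copies is singular with high probability. This example
is commutative, and our aim is to find what remains of the logarithm when such
examples are excluded.

We work with the general model
\begin{equation}\label{model}
X=A_0+\sum_{j=1}^NZ_j,
\end{equation}
where $A_0$ is a fixed $n\times n$ Hermitian matrix, $n\ge16$, and the $Z_j$ are
independent centered Hermitian random matrices with $\Vert Z_j\Vert\le R$ almost
surely. Put
$$
\sigma^2=\Big\Vert\sum_j\E Z_j^2\Big\Vert,\qquad
v^2=\sup_{\Vert A\Vert_\HS\le1}\sum_j\E\vert\Tr(AZ_j)\vert^2 .
$$
Thus $v^2$ is the norm of the covariance matrix of the $n^2$ entries of $X$. The
Gaussian matrix with the same mean and covariance as $X$ can be written
$G=A_0+\sum_ig_iA_i$, with $A_i$ Hermitian and $g_i$ independent standard
Gaussians. The free model of $X$ is $\Xf=A_0\otimes1+\sum_iA_i\otimes s_i$, where
$(s_i)$ is a free semicircular family. One has (see \cite[Lemma 2.5]{BBvH})
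\begin{equation}\label{pisier}
\max(\Vert A_0\Vert,\sigma)\le\Vert\Xf\Vert\le\Vert A_0\Vert+2\sigma .
\end{equation}

Bandeira, Boedihardjo and van Handel \cite{BBvH}, building on \cite{Tro18},
discovered that $G$ behaves like $\Xf$ when $v$ is small. Brailovskaya and van
Handel \cite{BvH} showed that $X$ behaves like $G$ when $R$ is small. Together
these works give the following, where $\spc$ denotes the spectrum.

\begin{theo}[\cite{BBvH}, \cite{BvH}]\label{known}
With probability at least $1-\frac1n$ we have
$\spc(X)\subset\spc(\Xf)+[-\Delta,\Delta]$, where
$$
\Delta=C\big(\sqrt{\sigma v}\,(\log n)^{3/4}
+\sigma^{2/3}R^{1/3}(\log n)^{2/3}+R\log n\big).
$$
\end{theo}

The terms involving $R$ are negligible when $R(\log n)^2\ll\sigma$. For the
extreme eigenvalues, Tropp \cite{Tro26} recently weakened this requirement to
$R\log n\ll\sigma$; see also \cite{Fock} for another recent approach to such
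inequalities. The bounds of \cite{BvH} and \cite{Tro26} keep the term $R\log n$
of Bernstein's inequality however small $v$ is. In particular they say nothing
about a sum of $o(\log n)$ contractions. For matrices with independent entries,
on the other hand, $R\sqrt{\log n}$ is known to suffice (\cite{BvH16},
\cite{LvHY}).

Our main result says that the square root is the correct power for arbitrary
independent sums, once $v$ is polynomially small. Throughout, $C$ and $c$ are
positive universal constants whose value may vary, and $C(\alpha)$, $c(\alpha)$,
$C(\alpha,\eta)$ depend only on the indicated parameters.

\begin{theo}\label{main}
Let $X$ be as in \eqref{model} and let $\alpha,\eta\in(0,1]$. With probability at
least $1-\frac1n$ we have $\spc(X)\subset\spc(\Xf)+[-\Delta,\Delta]$, where
$$
\Delta=\eta\Vert\Xf\Vert
+C(\alpha,\eta)\Big(n^\alpha v+R\sqrt{\log n}\,(\log\log n)^{3/2}\Big).
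$$
\end{theo}

Suppose for instance that $\Vert A_0\Vert\le C\sigma$, $v\le n^{-c}\sigma$ and
$R\le\sigma(\log n)^{-\beta}$. Then all the eigenvalues of $X$ are within
$o(\sigma)$ of $\spc(\Xf)$ for every $\beta>\frac12$, whereas
Theorem~\ref{known} needs $\beta>2$. We will see that the conclusion is false for
every $\beta<\frac12$. If the leading constant is not an issue, the iterated
logarithm can be reduced, and for short sums it disappears.

\begin{theo}\label{norm}
Let $X$ be as in \eqref{model} and let $\alpha\in(0,1]$. Then
\begin{align}
\E\Vert X-A_0\Vert&\le C\sigma
+C(\alpha)\big(n^\alpha v+R\sqrt{\log n}\,\log\log n\big),\label{bernstein}\\
\E\Vert X-A_0\Vert&\le
C(\alpha)\big(n^\alpha v+R\sqrt{\log n}+R\sqrt{N\log N}\big).\label{hoeffding}
\end{align}
\end{theo}

To return to the problem of \cite{You}, we give a name to the relevant matrix
decorrelation property.

\begin{defi}[Property $(MD)$]
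A positive semi-definite $n\times n$ random matrix $B$ with $\E B=I_n$ satisfies
$(MD)$ with parameters $K\ge1$ and $\alpha\in(0,1]$ if $\Vert B\Vert\le K$ almost
surely and
$$
\E\vert\Tr A(B-I_n)\vert^2\le Kn^{-\alpha}\Vert A\Vert_\HS^2
\quad\text{for every matrix }A.
$$
\end{defi}

\begin{theo}\label{sample}
Let $B_1,\dots,B_N$ be independent copies of a matrix satisfying $(MD)$, and let
$\varepsilon\in(0,1)$. Then $\E\Vert\frac1N\sum_jB_j-I_n\Vert\le\varepsilon$ as
soon as
$$
N\ge C(\alpha)\min\Big\{\frac{K\sqrt{\log n}}{\varepsilon}
+\frac{K^2}{\varepsilon^2}\log\frac{eK}{\varepsilon},\ \
\frac{K\sqrt{\log n}\,\log\log n}{\varepsilon}+\frac{K}{\varepsilon^2}\Big\}.
$$
\end{theo}

\begin{theo}\label{optimal}
Let $\alpha\in(0,1)$ and $n\ge C(\alpha)$. There is a real random matrix $B$
satisfying $(MD)$ with parameters $2$ and $\alpha$ whose independent copies have
the following properties. If $N\le c(\alpha)\sqrt{\log n}$, then
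$\sum_{j\le N}B_j$ is singular with probability at least $\frac12$. Moreover, for
every $N$,
$$
\E\Big\Vert\frac1N\sum_{j=1}^NB_j-I_n\Big\Vert\ge
c(\alpha)\min\Big\{1,\ \frac1{\sqrt N}+\frac{\sqrt{\log n}}N\Big\}.
$$
\end{theo}

So for fixed $K\ge2$, $\alpha<1$ and small fixed $\varepsilon$, the optimal
number of samples under $(MD)$ is of order $\sqrt{\log n}$. We do not know
whether the iterated logarithms in Theorem~\ref{main} and in \eqref{bernstein}
are necessary. Note also that our bounds ask more of $v$ than
Theorem~\ref{known}, so they complement it rather than contain it.

Let us describe the method. As in the barrier arguments of \cite{BSS}, \cite{SV}
and \cite{You}, we follow a potential while summands are added. We show that a
new summand acts very weakly between the extreme eigenvectors of the current sum,
even on events of probability $n^{-C}$. This yields a differential inequality for
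the potential, which settles the case $\sigma^2\le R^2\log n$. The general case
follows by extrapolating a polynomial in the proportion of summands kept. This
last step is in the spirit of the polynomial method of \cite{CGTvH}, where the
variable is the inverse of the dimension.

Section 2 gives examples. In section 3 we deduce Theorems~\ref{main},
\ref{norm} and \ref{sample} from two moment estimates (Theorem~\ref{small},
Theorem~\ref{comparison}). The second is derived from the first in section 4.
The first is proved in section 5 from two further results (Theorem~\ref{step},
Theorem~\ref{local}), to which sections 6 and 7 are devoted. Section 8 contains
the proof of Theorem~\ref{optimal}.

\section{Property $(MD)$ and examples}

Apart from the bound on the norm, $(MD)$ concerns second moments only. It
requires no independence between the entries and no invariance.

\subsection{Orthogonal families}

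\begin{prop}
Let $A_1,\dots,A_M$ be Hermitian contractions which are pairwise orthogonal for
the trace inner product, with $M\ge n^{1+\alpha}$. If $B$ is uniform on the $2M$
matrices $I_n\pm A_i$, then $B$ satisfies $(MD)$ with parameters $2$ and $\alpha$.
\end{prop}

\begin{proof}
Since $\Vert A_i\Vert_\HS^2\le n$, Bessel's inequality gives
$\frac1M\sum_i\vert\Tr(AA_i)\vert^2\le\frac nM\Vert A\Vert_\HS^2$.
\end{proof}

For fixed $\varepsilon$, about $\sqrt{\log n}$ samples therefore suffice for every
such family. This fails for $M=n$. Indeed, take for $A_i$ the diagonal matrices
given by the characters of $\mathbb F_2^k$, with $n=2^k$. With high probability
$k/2$ random characters correspond to linearly independent vectors. They then
realize every pattern of signs, and the sum of the $B_j$ is singular.

\subsection{The edge of the spectrum}

Let $Z$ be a centered Hermitian random matrix with $\E Z^2=I_n$,
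$\Vert Z\Vert\le C$ and $\E\vert\Tr(AZ)\vert^2\le n^{-c}\Vert A\Vert_\HS^2$. A
random signed Pauli string, as studied in \cite{CDBBT}, is one example. For the
normalized sum $X=N^{-1/2}\sum_jZ_j$ of independent copies we have $\sigma=1$,
$R=C/\sqrt N$ and $v\le n^{-c/2}$. Theorem~\ref{main} gives
$\Vert X\Vert\le2+o(1)$ with high probability as soon as
$$
N\gg\log n\,(\log\log n)^3 .
$$
The general bounds of \cite{BvH} and \cite{Tro26} require respectively
$N\gg(\log n)^4$ and $N\gg(\log n)^2$. By Remark~\ref{threshold}, the conclusion
can fail for $N$ of order $\log n$.

\section{Proof of Theorems~\ref{main}, \ref{norm} and \ref{sample}}

We write $\tr=\frac1n\Tr$ and, for a random matrix $A$,
$\Vert A\Vert_q=(\E\tr\vert A\vert^q)^{1/q}$. These norms increase with $q$ and
satisfy H\"older's inequality, and $\E\Vert A\Vert^q\le n\Vert A\Vert_q^q$. We say
that $Z$ is symmetrically distributed if $Z$ and $-Z$ have the same law. A pair
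$(p,\ell)$, where $p\ge2$ is an integer, is called \emph{admissible} if
$$
p\ge\log n\qquad\text{and}\qquad C_*(\log p)^2\le\ell\le p .
$$
Here $C_*$ is a large universal constant fixed in section 5. In particular $p$
and $\ell$ are then large.

\begin{theo}\label{small}
Let $(p,\ell)$ be admissible. Suppose that the $Z_j$ are symmetrically
distributed, $R=1$, $\sigma^2\le p$ and $v\le e^{-\ell}$. Then
$$
\Big\Vert\sum_jZ_j\Big\Vert_{2p}\le C\sqrt{p/\ell}\,\sqrt{p\log p}.
$$
If moreover $N\le p$, then
$\Vert\sum_jZ_j\Vert_{2p}\le C\sqrt{p/\ell}\,\sqrt{p+N\log p}$.
\end{theo}

\begin{theo}\label{comparison}
Let $(p,\ell)$ be admissible and $v\le e^{-\ell}R$. Put
$$
\Delta_r=C\Big(1+\frac{\sigma^2}{R^2p}\Big)^{1/r}R\sqrt{p/\ell}\,\sqrt{p\log p}.
$$
Let $f(x)=\sum_{i\le D}c_ix^i$ be a real polynomial and $q\ge2$ an even integer
with $qD\le2p$. Then, with $r=3$,
$$
\Vert f(X)\Vert_q\le\Vert f(G)\Vert_q
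+\sum_{i\le D}\vert c_i\vert
\big[(\Vert G\Vert_{2p}+\Delta_r)^i-\Vert G\Vert_{2p}^i\big].
$$
If the $Z_j$ are symmetrically distributed, the same holds with $r=4$.
\end{theo}

We use two known facts. Let $h$ be the largest distance from a point of $\spc(G)$
to $\spc(\Xf)$. By \cite[Theorem 2.1]{BBvH}, for $u\ge0$ we have
$h\le C(\sqrt{\sigma v}(\log n)^{3/4}+vu)$ with probability at least
$1-e^{-u^2}$. Integrating, and using \eqref{pisier}, we get for $p\ge\log n$
\begin{equation}\label{gauss}
(\E h^{2p})^{\frac1{2p}}\le C\big(\sqrt{\sigma v}\,p^{3/4}+v\sqrt p\big),
\qquad\Vert G-A_0\Vert_{2p}\le C(\sigma+vp^{3/2}).
\end{equation}
The second fact collects classical estimates.

\begin{lem}\label{classical}
Suppose $R=1$ and $\sigma^2\le sp$, where $s\in(0,1]$ and $p\ge\log n$. Put
$\theta=1+\log\frac1s$, $S=\sum_jZ_j$ and $W=\Vert\sum_jZ_j^2\Vert$. Then
$$
\E e^{\theta\Vert S\Vert}\le2e^{4p}\qquad\text{and}\qquad\E e^{\theta W}\le e^{4p}.
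$$
In particular $\Vert S\Vert$ and $W$ have $L^{2p}$ norm at most $Cp/\theta$. If
the $Z_j$ are symmetrically distributed, then for $q\ge1$
\begin{equation}\label{doubling}
(\E\Vert S\Vert^{2q})^{1/2}\le C^q(1+\E\Vert S\Vert^q).
\end{equation}
\end{lem}

\begin{proof}
The matrix Bennett and Chernoff estimates of \cite{Tro12} bound
$\E\Tr e^{\pm\theta S}$ and $\E\Tr e^{\theta\sum Z_j^2}$ by
$n\exp(e^\theta\sigma^2)\le e^{4p}$. In the symmetric case, the
Hoffmann-J{\o}rgensen inequality \cite[Proposition 6.7]{LT} reads
$\Pp(\Vert S\Vert>2u+1)\le4\Pp(\Vert S\Vert>u)^2$. Bound one factor on the right
by $u^{-q}\E\Vert S\Vert^q$ and integrate against $2qu^{2q-1}du$. This gives
$\E(\Vert S\Vert-1)_+^{2q}\le8\cdot4^q(\E\Vert S\Vert^q)^2$, hence
\eqref{doubling}.
\end{proof}

In the next two proofs we may assume that $n$ is larger than a constant depending
on $\alpha$ and, for Theorem~\ref{main}, on $\eta$. Indeed,
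$\sigma^2\le\E\Vert X-A_0\Vert_\HS^2\le n^2v^2$ and
$\Vert\Xf-A_0\otimes1\Vert\le2\sigma$, so for bounded $n$ the statements follow
from Markov's inequality and perturbation of the spectrum. We put
$$
R'=\max(R,n^{\alpha/2}v),\qquad\ell=\tfrac\alpha2\log n,
$$
so that $\Vert Z_j\Vert\le R'$ and $v\le e^{-\ell}R'$.

\begin{proof}[Proof of Theorem~\ref{main}]
By homogeneity assume $\Vert\Xf\Vert=1$, so that $\sigma\le1$. Put
$\rho=n^\alpha v+R\sqrt{\log n}(\log\log n)^{3/2}$.

The function $g(x)=\operatorname{dist}(x,\spc(\Xf))$ is $1$-Lipschitz. By
Jackson's theorem there is a polynomial $f_0$ of degree at most $C/\eta$ with
$\vert f_0-g\vert\le\eta/100$ on $[-2,2]$. Let $f(x)=f_0(x)^2+(2x/3)^{2k}$, with
$k$ large in terms of $\eta$. Then
$$
0\le f\le\eta^2/100\ \text{ on }\spc(\Xf),\qquad
f(x)\ge\eta^2/2\ \text{ whenever }g(x)>\eta .
$$
The degree $D$ and the coefficients $c_i$ of $f$ are bounded in terms of $\eta$
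only.

Take $q=2\lceil\log n\rceil$ and $p=qD/2$. For large $n$ the pair $(p,\ell)$ is
admissible. The quantity $\Delta_3$, computed with $R'$, and the $L^{2p}$ norm of
$h$ are both at most
$$
\tau=C(\alpha,\eta)(\rho+\rho^{1/3}).
$$
In particular $\Vert G\Vert_{2p}\le1+\tau$. Recall that by Markov's inequality
$\Pp(\Vert A\Vert>e\Vert A\Vert_q)\le ne^{-q}\le\frac1n$.

We have $\Vert f(G)\Vert\le\eta^2/100+\sum_i\vert c_i\vert[(1+h)^i-1]$. Hence
Minkowski's inequality and Theorem~\ref{comparison} give
$$
\Vert f(X)\Vert_q\le\eta^2/100+\sum_i\vert c_i\vert\big[(1+2\tau)^i-1\big].
$$
If $\rho$ is smaller than a suitable $\rho_0(\alpha,\eta)>0$, this is at most
$\eta^2/10$. Then, with probability at least $1-\frac1n$, we have
$\Vert f(X)\Vert<\eta^2/2$, so that $g\le\eta$ on $\spc(X)$.

If $\rho\ge\rho_0$, we apply Theorem~\ref{comparison} to the polynomial $x$
instead. With probability at least $1-\frac1n$ we get
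$\Vert X\Vert\le e(1+2\tau)$, so that $g\le1+\Vert X\Vert\le C(\alpha,\eta)\rho$
on $\spc(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{norm}]
Assume $A_0=0$. By symmetrization, which costs a factor $2$ and preserves
$\sigma$, $v$ and $R$, we may assume that the $Z_j$ are symmetrically
distributed. Take $p=\lceil\log n\rceil$. By Theorem~\ref{comparison} with
$f(x)=x$ and $r=4$, and by \eqref{gauss},
\begin{equation}\label{intermediate}
\E\Vert X\Vert\le C(\sigma+vp^{3/2})
+C(\alpha)\Big(R'\sqrt{p\log p}+\big(\sigma R'\sqrt p\,\log p\big)^{1/2}\Big).
\end{equation}
The inequality of arithmetic and geometric means gives \eqref{bernstein}.

For \eqref{hoeffding}, note that $\sigma\le R\sqrt N$. If $R<n^{\alpha/2}v$, the
claim follows from \eqref{bernstein}. So let $R'=R$. If $N>p$, the last bracket
in \eqref{intermediate} is at most $2R\sqrt{N\log N}$. If $N\le p$, we use the
second part of Theorem~\ref{small} together with $N\log p\le p+2N\log N$, which
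is seen by comparing $N$ with $\sqrt p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sample}]
For $Z_j=B_j-I_n$ we can take $R=K$. Since $B^2\preceq KB$ we have
$\sigma^2\le NK$, and $(MD)$ gives $n^{\alpha/2}v\le\sqrt{NK}$. It remains to apply
Theorem~\ref{norm} with $\alpha/2$ and divide by $N$.
\end{proof}

\section{Proof of Theorem~\ref{comparison}}

Assume $R=1$. Let $G_j$ and $G_j'$ be centered Gaussian Hermitian matrices with
the covariance of $Z_j$, all the matrices $Z_j,G_j,G_j'$ being independent, and
take $G=A_0+\sum_jG_j$. As in Wick ordering, we cancel the second moments by
adding an imaginary Gaussian. Put
$$
Y_j=Z_j+\mathrm iG_j',\qquad Y(s)=\sum_j\delta_jY_j,\qquad Y=Y(1),
$$
where the $\delta_j\in\{0,1\}$ are independent of each other and of the rest,
with mean $s$.

We have $G+Y=X+\sum_j(G_j+\mathrm iG_j')$. The last sum is independent of $X$, and
its law is invariant under multiplication by complex numbers of modulus one. By
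the mean value property of polynomials,
\begin{equation}\label{wick}
\E\tr f(X)^q=\E\tr f(G+Y)^q .
\end{equation}

\subsection{Small values of $s$}

Let $s_0=\min(1,p/\sigma^2)$ and $s\le s_0$. Symmetrize, and apply
Theorem~\ref{small} to the matrices $\pm\delta_jZ_j$ with independent random
signs. This bounds $\Vert\sum_j\delta_jZ_j\Vert_{2p}$ by
$C\sqrt{p/\ell}\sqrt{p\log p}$.

Given $\delta$, the matrix $\sum_j\delta_jG_j'$ is Gaussian. Its covariance
parameter is at most $v\le p^{-3/2}$, and its variance parameter is
$\sigma_\delta^2=\Vert\sum_j\delta_j\E Z_j^2\Vert$. By Jensen's inequality and
Lemma~\ref{classical}, $\E\sigma_\delta^{2p}\le(Cp)^p$. So \eqref{gauss} gives
$\Vert\sum_j\delta_jG_j'\Vert_{2p}\le C\sqrt p$. Altogether
$$
\Vert Y(s)\Vert_{2p}\le\beta:=C\sqrt{p/\ell}\,\sqrt{p\log p}
\qquad\text{for }s\le s_0 .
$$

\subsection{Extrapolating to $s=1$}

Write $f(G+Y)=f(G)+\sum_wc_{\vert w\vert}w(G,Y)$, where $w$ runs over the words
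in two letters, of length $\vert w\vert\le D$, which contain $Y$. Expand the
$q$-th power in \eqref{wick} accordingly. Consider one of the resulting products
of $q$ factors, and suppose that it contains the letter $Y$ exactly $d$ times. Let
$\varphi(s)$ be its expected normalized trace when $Y$ is replaced by $Y(s)$.

We claim that $\varphi$ is a polynomial of degree at most $d/r$. To see this,
expand each $Y(s)$ as a sum over $j$. A term with $k$ distinct indices has
expectation $s^k$ times a constant. Now $\E Y_j=0$ and $\E Y_j\otimes Y_j=0$, and
in the symmetric case also $\E Y_j^{\otimes3}=0$. So the constant vanishes unless
every index present occurs at least $r$ times, which proves the claim.

By the extremal property of Chebyshev polynomials,
$$
\vert\varphi(1)\vert\le(4/s_0)^{d/r}\max_{[0,s_0]}\vert\varphi\vert .
$$
On $[0,s_0]$ we use H\"older's inequality. Each factor $f(G)$ contributes
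$\Vert f(G)\Vert_q$. Since $qD\le2p$, a word of length $i$ with $a$ letters $Y$
contributes at most $\vert c_i\vert\Vert G\Vert_{2p}^{i-a}\beta^a$. The same bound
therefore holds at $s=1$ with $\beta$ replaced by
$(4/s_0)^{1/r}\beta\le\Delta_r$. Summing over all the products,
$$
\E\tr f(X)^q\le\Big(\Vert f(G)\Vert_q+\sum_i\vert c_i\vert
\sum_{a=1}^i\binom ia\Vert G\Vert_{2p}^{i-a}\Delta_r^a\Big)^q,
$$
which is the assertion.\qed

\section{Proof of Theorem~\ref{small}}

From now on $q=2p$. For Hermitian matrices $S$ and $Z$ define
\begin{align*}
\mathcal D(S,Z)&=\Tr(S+Z)^q-\Tr S^q-q\Tr(S^{q-1}Z),\\
\mathcal E(S,Z)&=q\Tr Z\big((S+Z)^{q-1}-S^{q-1}\big),
\end{align*}
and let $P_S$ be the spectral projection of $S$ on
$\{x:\vert x\vert>\Vert S\Vert/4\}$. The first result we need is deterministic and
describes the effect of one summand.

\begin{theo}\label{step}
Let $p\ge\log n$ and $\Vert Z\Vert\le1$. Then $\mathcal E(S,Z)\ge0$ and
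\begin{equation}\label{crude}
0\le\mathcal D(S,Z)\le q^2(\Vert S\Vert+1)^q\Tr Z^2 .
\end{equation}
There is a universal constant $C_0$ such that, if $\Vert S\Vert\ge C_0\sqrt p$ and
$1\le m\le p$, then
\begin{equation}\label{fine}
\mathcal D(S,Z)\le C\Big(\frac{\mathcal E(S,Z)}m+\Tr(S^qZ^2)
+\Vert S\Vert^q\tr Z^2+pe^m\Tr(S^qZP_SZ)\Big).
\end{equation}
\end{theo}

The second result controls the last term of \eqref{fine}. Put
$$
\Phi(A)=\sum_{j=1}^N\E Z_jAZ_j\quad\text{for deterministic }A.
$$
This is a fixed positive linear map with $\Vert\Phi(A)\Vert\le\sigma^2\Vert A\Vert$.
When it is applied to a random matrix, the argument is not integrated.

\begin{theo}\label{local}
There is a universal constant $c_0>0$ with the following property. Let $L\ge1$,
suppose that $C_*$ is large enough in terms of $L$, and assume the hypotheses of
Theorem~\ref{small}. Fix $J\subset\{1,\dots,N\}$ and put
$$
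k=\lceil Lp/\ell\rceil,\qquad S=\sum_{j\in J}Z_j,\qquad
W=\Big\Vert\sum_{j\in J}Z_j^2\Big\Vert .
$$
With probability at least $1-e^{-Lp}$, we have
$\Vert\Phi(P_S)\Vert\le2pe^{-2m}$ for every even integer $m$ such that
\begin{equation}\label{range}
2\le m\le\sqrt\ell,\qquad km\le c_0\Vert S\Vert,\qquad kmW\le c_0\Vert S\Vert^2 .
\end{equation}
\end{theo}

\begin{proof}[Proof of Theorem~\ref{small}]
Let $\delta_j\in\{0,1\}$ be independent selectors of mean $s$, independent of the
$Z_j$. Our potential is the polynomial
$$
\Psi(s)=\E\Tr S^q,\qquad\text{where }S=\sum_j\delta_jZ_j .
$$
With $S_j=S-\delta_jZ_j$, and since $\E Z_j=0$,
$$
\Psi'(s)=\sum_j\E\,\mathcal D(S_j,Z_j)\ge0 .
$$
We estimate this derivative for $0<s\le\frac12$. The universal constant $L$ will
be chosen below. It determines $C_*$ and $k$, and then $C_1$ is taken large
enough. We treat the two assertions together by setting
\begin{align*}
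&\text{case A:}&T^2&=C_1kp\log p,&w&=\frac{(L+4)p}{1+\log(1/s)},\\
&\text{case B ($N\le p$):}&T^2&=C_1k(p+N\log p),&w&=1+\sum_j\delta_j .
\end{align*}
Since $p\le k\ell\le2Lp$, it suffices to prove that $\Psi(1)\le(CT)^q$.

In both cases $\Vert\sum_j\delta_jZ_j^2\Vert\le w$ with probability at least
$1-e^{-Lp}$; in case A this comes from Lemma~\ref{classical}. Let $m$ be the
largest even integer not exceeding $\min(\sqrt\ell,\,c_0T^2/(kw))$. It depends
only on $s$ and $\delta$. For $C_*$ and $C_1$ large we have
\begin{equation}\label{m}
m\ge\log p,\quad km\le c_0T,\quad T\ge C_0\sqrt p,\quad
\frac1m\le\frac2{\sqrt\ell}+\frac{2kw}{c_0T^2}.
\end{equation}
Let $\Omega$ be the event that $\Vert S\Vert\ge T$ and
$\Vert\Phi(P_S)\Vert\le2pe^{-2m}$. By Theorem~\ref{local}, applied conditionally
on $\delta$,
\begin{equation}\label{bad}
\Pp\big(\{\Vert S\Vert\ge T\}\setminus\Omega\big)\le2e^{-Lp}.
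\end{equation}

Denote by $m_j$ and $\Omega_j$ the objects $m$ and $\Omega$ computed with
$\delta_j$ replaced by $0$. We bound $\mathcal D(S_j,Z_j)$ by \eqref{fine}, with
parameter $m_j$, on $\Omega_j$, and by \eqref{crude} outside $\Omega_j$. In all
the terms except the one containing $\mathcal E$, we integrate $Z_j$ first. What
remains is a non-negative function of $(S_j,m_j,1_{\Omega_j})$. This triple is
independent of $\delta_j$ and equals $(S,m,1_\Omega)$ when $\delta_j=0$, so the
subscript can be dropped at the cost of a factor $\frac1{1-s}\le2$. Summing over
$j$, we obtain $s\Psi'(s)\le H_1+H_2+H_3$, where
\begin{align*}
H_1&=C\,\E\sum_j\delta_j\,\mathcal E(S_j,Z_j)/m_j,\\
H_2&=Cs\,\E\,1_\Omega\big(\sigma^2\Tr S^q+pe^m\Tr S^q\Phi(P_S)\big),\\
H_3&=2q^2n\sigma^2\,\E\,1_{\Omega^c}(\Vert S\Vert+1)^q .
\end{align*}

Since $\sigma^2\le p$ and $m\ge\log p$, we have $H_2\le Csp\Psi(s)$. By
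\eqref{bad}, the Cauchy--Schwarz inequality and \eqref{doubling},
$$
H_3\le(CT)^q+C^pe^{-Lp/2}(1+\Psi(s)),
$$
where $C$ does not depend on $L$ or $C_1$. We fix $L$ so that
$C^pe^{-Lp/2}\le1$.

For $H_1$, note that $m_j\ge m$. Conditionally on $\delta$, the quantity
$\Tr Z_jS_j^{q-1}$ is centered, so $\sum_j\delta_j\mathcal E(S_j,Z_j)$ has the same
conditional expectation as $q\Tr S^q$. With \eqref{m} this gives
$$
H_1\le\frac{Cp}{\sqrt\ell}\Psi(s)+\frac{Ckp}{T^2}\,\E\big(w\Tr S^q\big).
$$
In case A, $w$ is deterministic. In case B, differentiating the law of $\delta$
shows that
$$
\E\big(w\Tr S^q\big)=(1+sN)\Psi(s)+s(1-s)\Psi'(s).
$$
Since $Ckp/T^2\le C/C_1\le\frac12$, the term containing $\Psi'$ can be moved to
the left-hand side. In both cases, the function $\widetilde\Psi=\Psi+(CT)^q$
satisfies
$$
\frac{s\widetilde\Psi'(s)}{\widetilde\Psi(s)}\le
Cp\Big(s+\frac1{\sqrt\ell}+\frac1{(1+\log(1/s))\log p}\Big).
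$$
The integral of the right-hand side against $ds/s$ over
$[e^{-\sqrt\ell},\frac12]$ is at most $Cp$. At the left endpoint,
Lemma~\ref{classical} gives
$$
\Psi(e^{-\sqrt\ell})\le n(Cp/\sqrt\ell)^q\le(CT)^q .
$$
Hence $\Psi(\frac12)\le(CT)^q$. Finally
$\sum_jZ_j=\sum_j\delta_jZ_j+\sum_j(1-\delta_j)Z_j$, so that
$\Psi(1)\le2^q\Psi(\frac12)$.
\end{proof}

\section{Proof of Theorem~\ref{step}}

\subsection{Notations}

Put $H=S+Z$, $t=\Vert S\Vert$, $P=P_S$ and $Q=I_n-P$. Let $(u_a)$ and $(\psi_c)$
be orthonormal bases of eigenvectors of $S$ and $H$, with eigenvalues $(x_a)$ and
$(y_c)$, and let $\pi_{ac}=\vert\langle u_a,\psi_c\rangle\vert^2$. Then
\begin{equation}\label{overlap}
\pi_{ac}(y_c-x_a)^2=\vert\langle Zu_a,\psi_c\rangle\vert^2 .
\end{equation}
Define
$$
d(x,y)=y^q-x^q-qx^{q-1}(y-x),\qquad\epsilon(x,y)=q(y-x)(y^{q-1}-x^{q-1}).
$$
These functions are non-negative, and
$$
\mathcal D=\sum_{a,c}\pi_{ac}\,d(x_a,y_c),\qquad
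\mathcal E=\sum_{a,c}\pi_{ac}\,\epsilon(x_a,y_c).
$$
By Taylor's formula,
\begin{equation}\label{taylor}
d(x,y)\le q^2(y-x)^2\max(\vert x\vert,\vert y\vert)^{q-2}.
\end{equation}
Together with \eqref{overlap}, this proves \eqref{crude}.

For the convex function $g(x)=\vert x\vert^p$ we have
$$
d(x,y)=(g(y)-g(x))^2+2g(x)\big[g(y)-g(x)-g'(x)(y-x)\big]\ge(g(y)-g(x))^2 .
$$
Thus $\Vert g(H)-g(S)\Vert_\HS^2\le\mathcal D$. Since $\Vert Z\Vert\le1$, it follows
that
\begin{equation}\label{absorb}
\Tr(H^qZ^2)=\Vert Zg(H)\Vert_\HS^2\le2\Tr(S^qZ^2)+2\mathcal D .
\end{equation}
Assume now $t\ge C_0\sqrt p$, with $C_0\ge1$. We cover the pairs
$(x,y)=(x_a,y_c)$ by four classes.

\subsection{Pairs with $y^q>e^mx^q$}

We claim that $d\le C\epsilon/m$. By homogeneity take $y=1$, so that
$\vert x\vert<e^{-m/q}$ and $\vert x\vert^{q-1}\le e^{-m/2}$. If $x\ge0$, then
$d\le1$ and $\epsilon\ge q(1-e^{-m/q})(1-e^{-m/2})\ge cm$. If $x<0$, then
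$d\le1+2qe^{-m/2}$ and $\epsilon\ge q$. So these pairs contribute at most
$C\mathcal E/m$.

\subsection{Pairs with $\vert y\vert<3t/8$ and $\vert x\vert\le t/2$}

By \eqref{taylor} and \eqref{overlap}, and since $n\le e^p$, they contribute at
most
$$
q^2(t/2)^{q-2}\Tr Z^2\le16p\,4^{-p}\,t^q\Tr Z^2\le Ct^q\tr Z^2 .
$$

\subsection{Pairs with $\vert y\vert<3t/8$ and $\vert x\vert>t/2$}

Here $\vert y-x\vert\ge t/8$, so
$$
d(x,y)\le q\vert x\vert^{q-1}\vert y-x\vert\le16qt^{-2}x^q(y-x)^2 .
$$
By \eqref{overlap}, the contribution is at most $32\Tr(S^qZ^2)$.

\subsection{Pairs with $\vert y\vert\ge3t/8$ and $y^q\le e^mx^q$}

By \eqref{taylor} and \eqref{overlap},
$$
\pi_{ac}\,d(x_a,y_c)\le\frac{Cq^2}{t^2}(x_a^q+y_c^q)
\big(\vert\langle PZu_a,\psi_c\rangle\vert^2
+\vert\langle QZu_a,\psi_c\rangle\vert^2\big).
$$
In the part containing $P$ we use $y_c^q\le e^mx_a^q$ and sum over $c$. This gives
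at most $Cpe^m\Tr(S^qZPZ)$.

For the part containing $Q$, let $F$ be the spectral projection of $H$ on
$\{\vert y\vert\ge3t/8\}$. The identity $HFQ=FQS+FZQ$ gives
$\frac{3t}8\Vert FQ\Vert\le\frac t4\Vert FQ\Vert+1$, that is
$\Vert FQ\Vert\le8/t$. In the same way, $(y_c-S)Q\psi_c=QZ\psi_c$ gives
$\vert Q\psi_c\vert\le\frac8t\vert Z\psi_c\vert$ when $\vert y_c\vert\ge3t/8$. We sum
over $c$ first for the weight $x_a^q$, and over $a$ first for the weight $y_c^q$.
This part is then at most
$$
\frac{Cq^2}{t^2}\Big(\sum_ax_a^q\vert FQZu_a\vert^2
+\sum_{\vert y_c\vert\ge3t/8}y_c^q\vert ZQ\psi_c\vert^2\Big)
\le\frac{Cq^2}{t^4}\big(\Tr(S^qZ^2)+\Tr(H^qZ^2)\big).
$$
If $C_0$ is large, \eqref{absorb} bounds this by $\Tr(S^qZ^2)+\frac12\mathcal D$.
Adding the four contributions and moving $\frac12\mathcal D$ to the left proves
\eqref{fine}.\qed

\section{Proof of Theorem~\ref{local}}

\subsection{Notations}

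Put $t=\Vert S\Vert$ and fix an even $m$ with $2\le m\le\sqrt\ell$. Since
$P_S\preceq(4S/t)^m$, we have to bound $\Phi(S^m)$, and we do so through its
$2k$-th power. Put $M=2km$. For $C_*$ large we have $M\le4Lp/\sqrt\ell\le p$.
Divide $\{1,\dots,M\}$ into $2k$ consecutive \emph{groups} of length $m$, and
consider the multilinear map
$$
\mathcal F(T_1,\dots,T_M)=\Phi(T_1\cdots T_m)\,\Phi(T_{m+1}\cdots T_{2m})
\cdots\Phi(T_{M-m+1}\cdots T_M).
$$
Let $\pi$ be a partition of $\{1,\dots,M\}$. Denote by $V_\pi$ the sum of
$\mathcal F(Z_{j(1)},\dots,Z_{j(M)})$ over the maps $j:\{1,\dots,M\}\to J$ which
are constant on the blocks of $\pi$. Denote by $U_\pi$ the same sum restricted to
the maps which take distinct values on distinct blocks. Then
$$
\Phi(S^m)^{2k}=\sum_\pi U_\pi=\Gamma_1+\Gamma_2,
$$
where $\Gamma_1$ collects the partitions with at most $M/2$ singletons, and
$\Gamma_2$ the others.

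\subsection{Estimating $\Gamma_1$}

This estimate is deterministic. If $\pi$ has $d$ singletons and $d'$ other
blocks, then
\begin{equation}\label{V}
\Vert V_\pi\Vert\le p^{2k}\,t^d\,W^{d'} .
\end{equation}
This follows from a factorization into rows and columns, as in \cite{Buc}. Write
$\Phi(A)=\sum_iA_iAA_i$, where $\Vert\sum_iA_i^2\Vert=\sigma^2\le p$. Read the
product defining $V_\pi$ from right to left, and keep one tensor factor $\ell_2$
for each summation index which has occurred and will occur again. A singleton acts
as $S$. For a larger block, the first occurrence acts as the column
$(Z_j)_{j\in J}$ and the last as the corresponding row, both of norm $\sqrt W$.
The intermediate occurrences act as block diagonal contractions. Similarly, each
$\Phi$ gives a column and a row of norm $\sigma$. This proves \eqref{V}.

By M\"obius inversion, $U_\pi=\sum_{\pi'}\mu(\pi,\pi')V_{\pi'}$, the sum being over
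the partitions $\pi'$ coarser than $\pi$. Here
$\vert\mu(\pi,\pi')\vert=\prod_{I\in\pi'}(k_I-1)!$, where $k_I$ is the number of
blocks of $\pi$ inside $I$. A set of size $b$ has at most $2^{b-1}b!$ ordered
partitions, so
$$
\sum_\pi\vert\mu(\pi,\pi')\vert\le\prod_{I\in\pi'}2^{\vert I\vert-1}\vert I\vert!\,.
$$
Coarsening does not create singletons. Therefore
$$
\Vert\Gamma_1\Vert\le p^{2k}\sum_{d\le M/2}\binom Mdt^d\,\gamma_{M-d},
$$
where $\gamma_i$ is the sum of $\prod_I\big(2^{\vert I\vert}\vert I\vert!\,W\big)$
over the partitions of $\{1,\dots,i\}$ without singletons. By the exponential
formula, for $0<z\le\frac14$,
$$
\sum_i\gamma_i\frac{z^i}{i!}=\exp\Big(W\sum_{b\ge2}(2z)^b\Big)\le e^{8Wz^2}.
$$
Taking $z=\min(\frac14,\sqrt{M/W})$ gives
$\gamma_i\le e^{8M}(4M+\sqrt{MW})^i$ for $i\le M$. Under \eqref{range} we have
$4M+\sqrt{MW}\le\kappa t$, with $\kappa=8c_0+\sqrt{2c_0}$. So, for $c_0$ small
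enough,
\begin{equation}\label{gamma1}
\Vert\Gamma_1\Vert\le p^{2k}\big(2e^8\sqrt\kappa\,t\big)^M
\le p^{2k}\Big(\frac t{4e^2}\Big)^M .
\end{equation}

\subsection{Estimating $\Gamma_2$}

This is where $v$ enters. The next lemma is a form of the principle, due to
\cite{Tro18} and \cite{BBvH}, that crossings are small when $v$ is small.

\begin{lem}\label{crossing}
For deterministic matrices $A,A'$ and $x\in\mathbb C^n$,
$$
\sum_j\E\vert\Phi(AZ_jA')x\vert^2\le
v^4\sigma^2\Vert A\Vert^2\Vert A'\Vert^2\vert x\vert^2 .
$$
\end{lem}

\begin{proof}
Let $\nu$ be the sum of the laws of the $Z_j$. By duality, the definition of $v$
means that $\Vert\int\phi(Z)Z\,d\nu\Vert_\HS\le v\Vert\phi\Vert_{L^2(\nu)}$ for
scalar functions $\phi$. Put $\xi(Z)=A'Zx$, so that
$\Vert\xi\Vert_{L^2(\nu)}\le\sigma\Vert A'\Vert\vert x\vert$, and let
$y\in L^2(\nu;\mathbb C^n)$. The arrays
$$
\Xi_{abd}=\int Z_{ab}\,\xi_d(Z)\,d\nu,\qquad
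\Upsilon_{acd}=\int\overline{y_a(Z)}\,Z_{cd}\,d\nu
$$
have Euclidean norms at most $v\Vert\xi\Vert_{L^2(\nu)}$ and
$v\Vert y\Vert_{L^2(\nu)}$. Moreover
$$
\int y(Z)^*\Phi(AZA')x\,d\nu(Z)
=\iint y(Z)^*Z'AZ\,\xi(Z')\,d\nu(Z)\,d\nu(Z')
=\sum_{a,b,c,d}\Xi_{abd}A_{bc}\Upsilon_{acd}.
$$
The modulus of the last sum is at most
$v^2\Vert A\Vert\Vert\xi\Vert_{L^2(\nu)}\Vert y\Vert_{L^2(\nu)}$. Taking the
supremum over $y$ of norm one proves the lemma.
\end{proof}

Let $\pi$ have blocks $I_1,\dots,I_r$, of which more than $M/2$ are singletons,
and let $b(i)$ be the label of the block containing $i$. We first decouple the
blocks. Give the elements $j\in J$ independent uniform colours
$\chi(j)\in\{1,\dots,r\}$. Given the colours, let the $\zeta_j$ be independent and
uniform on the $\vert I_{\chi(j)}\vert$-th roots of unity. Put
$$
S^{(b)}=\sum_{j\in J:\ \chi(j)=b}\zeta_jZ_j .
$$
A product of $\vert I_b\vert$ variables $\zeta_j$ of colour $b$ has mean $1$ if all
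its indices are equal, and mean $0$ otherwise. Also, $r$ distinct indices receive
the colours $1,\dots,r$ in a prescribed order with probability $r^{-r}$. Hence
\begin{equation}\label{decouple}
U_\pi=r^r\,\E_{\chi,\zeta}\,\mathcal F\big(S^{(b(1))},\dots,S^{(b(M))}\big).
\end{equation}

Fix $\chi$ and $\zeta$. The matrices $S^{(b)}$ are independent. By
Lemma~\ref{classical}, applied to the real and imaginary parts of the $\zeta_j$,
the $L^{2p}$ norm of $\Vert S^{(b)}\Vert$ is at most $Cp$.

The singletons of $\pi$ meet at least $k$ groups. Select $k$ singletons lying in
different groups, and condition on the matrices $S^{(b)}$ of all the other blocks.
The $2k$ factors of $\mathcal F$ are then independent. A factor with a selected
singleton has the form $\Phi(AS^{(b)}A')$, with $A$ and $A'$ fixed. Since the
$Z_j$ are independent and centered, Lemma~\ref{crossing} gives
$$
\E\vert\Phi(AS^{(b)}A')x\vert^2\le
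v^4p\,\Vert A\Vert^2\Vert A'\Vert^2\vert x\vert^2 .
$$
For the other $k$ factors we use $\Vert\Phi(A)\Vert\le p\Vert A\Vert$. Apply these
bounds one factor after the other to each vector of an orthonormal basis, and then
remove the conditioning by H\"older's inequality, using $M\le p$. This yields
$$
\E\big\Vert\mathcal F\big(S^{(b(1))},\dots,S^{(b(M))}\big)\big\Vert_\HS^2
\le n\,v^{4k}\,p^{3k}\,(Cp)^{2M}.
$$
Both $r^r$ and the number of partitions are at most $p^M$. By \eqref{decouple} and
Markov's inequality,
$$
\Pp\big(\Vert\Gamma_2\Vert>e^{-2M}\big)\le n\,v^{4k}\,p^{CM}
\le\exp\big(p-4k\ell+2Ck\sqrt\ell\log p\big)\le e^{-2k\ell},
$$
where we used $p\le k\ell$ and $\ell\ge C_*(\log p)^2$.

\subsection{Conclusion}

Since $\sqrt\ell\,e^{-2k\ell}\le e^{-Lp}$, with probability at least $1-e^{-Lp}$
we have $\Vert\Gamma_2\Vert\le e^{-2M}$ for all the values of $m$ at once. On this
event, let $m$ satisfy \eqref{range}; then $t\ge4$. As $\Phi(S^m)$ is Hermitian,
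\eqref{gamma1} gives
$$
\Vert\Phi(S^m)\Vert\le\big(\Vert\Gamma_1\Vert+\Vert\Gamma_2\Vert\big)^{\frac1{2k}}
\le p\Big(\frac t{4e^2}\Big)^m+e^{-2m}.
$$
Therefore $\Vert\Phi(P_S)\Vert\le(4/t)^m\Vert\Phi(S^m)\Vert\le2pe^{-2m}$.\qed

\section{Random Pauli matrices}

In the diagonal example of the introduction, $N$ signs agree with probability
$2^{-N}$, which produces the threshold $\log n$. Here we use that $N$ random Pauli
strings commute with probability about $2^{-N^2/2}$ or more, whatever their
dimension.

Let $d=2^k$. For $a,b\in\mathbb F_2^k$ define an orthogonal $d\times d$ matrix by
$U_{a,b}\,e_x=(-1)^{b\cdot x}e_{x+a}$ for $x\in\mathbb F_2^k$. The matrices
$d^{-1/2}U_{a,b}$ form an orthonormal basis for the trace inner product. The
matrix $U_{a,b}$ is symmetric when $a\cdot b=0$, and it commutes with $U_{a',b'}$
when $a\cdot b'+a'\cdot b=0$. Let $U=\pm U_{a,b}$, where $a$, $b$ and the sign are
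independent and uniform. Then
\begin{equation}\label{pauli}
\E U=0,\qquad\E\vert\Tr(AU)\vert^2=\Vert A\Vert_\HS^2/d .
\end{equation}

\begin{lem}\label{fixed}
With probability at least $2^{-3N^2}$, independent copies $U_1,\dots,U_N$ of $U$
have a common non-zero fixed vector.
\end{lem}

\begin{proof}
Suppose that the common fixed space $E$ of $U_1,\dots,U_{j-1}$ is non-zero. The
pairs $(a,b)$ for which $U_{a,b}$ commutes with these matrices form a subspace of
codimension at most $j-1$. On this subspace, $1+a\cdot b$ is a non-zero polynomial
function of degree at most two over $\mathbb F_2$, so it is non-zero on at least a
quarter of the points. For such a pair, $U_{a,b}$ is a symmetric involution which
preserves $E$, and at least one of $\pm U_{a,b}$ fixes a non-zero vector of $E$.
The fixed space thus survives step $j$ with conditional probability at least
$2^{-j-2}$. Finally $\sum_{j\le N}(j+2)\le3N^2$.
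\end{proof}

\begin{proof}[Proof of Theorem~\ref{optimal}]
Choose $d=2^k$ with $n^\alpha\le d<2n^\alpha$. Let $Z$ be block diagonal, with
$\lfloor n/2d\rfloor$ independent blocks distributed as
$$
\begin{pmatrix}0&U\\U^t&0\end{pmatrix}
$$
and a zero block to complete the dimension. Put $B=I_n+Z$. Then
$0\preceq B\preceq2I_n$ and $\E B=I_n$. By \eqref{pauli},
$\E\vert\Tr(AZ)\vert^2\le\frac2d\Vert A\Vert_\HS^2$, so $B$ satisfies $(MD)$.

Let $N_0$ be the largest integer with $2^{3N_0^2}\le\lfloor n/2d\rfloor$. For large
$n$ we have $N_0\ge c(\alpha)\sqrt{\log n}$. Let $N\le N_0$. By Lemma~\ref{fixed}
and the independence of the blocks, with probability at least $1-e^{-1}$ there is
a block in which the $N$ copies of $U$ fix a common vector $x\ne0$. The vector
$(x,-x)$ of this block is then in the kernel of every $B_j$. Hence $\sum_jB_j$ is
singular and $\Vert\sum_jZ_j\Vert=N$.

By Jensen's inequality, $\E\Vert\sum_{j\le N}Z_j\Vert$ is non-decreasing in $N$. It
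is therefore at least $\frac12\min(N,N_0)$. It is also at least
$\E\vert\sum_jZ_je_1\vert\ge\sqrt{N/3}$, because the $Z_je_1$ are independent
symmetric unit vectors, whose sum has second moment $N$ and fourth moment at most
$3N^2$. These two bounds give the last assertion.
\end{proof}

\begin{Rq}\label{threshold}
Let $X=\sum_{j\le N}Z_j$ in this example. Then $R=1$, $\sigma=\sqrt N$,
$\Vert\Xf\Vert\le2\sqrt N$ and $v\le\sqrt2\,n^{-\alpha/2}\sigma$, where $\alpha<1$ is
arbitrary.

For $N=N_0$ we have $\Vert X\Vert=N_0$ with probability at least $\frac12$. So, when
the exponent of $n$ in Theorems~\ref{main} and \ref{norm} is smaller than
$\frac12$, the terms containing $R\sqrt{\log n}$ cannot be replaced by
$o(R\sqrt{\log n})$.

For $N=\lfloor N_0^2/16\rfloor$, the symmetry of $\sum_{j>N_0}Z_j$ shows that
$\Vert X\Vert\ge N_0\ge4\sigma$ with probability at least $\frac14$, although
$R\le C(\alpha)\sigma/\sqrt{\log n}$. Thus the condition
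$R\le\sigma(\log n)^{-\beta}$ does not exclude outliers for any $\beta<\frac12$.
\end{Rq}

\end{document}
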